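\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\BR}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\al}{\alpha}
\newcommand{\Ga}{\Gamma}
\newcommand{\vf}{\varphi}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sixj}[6]{\left\{\begin{smallmatrix}#1&#2&#3\\#4&#5&#6\end{smallmatrix}\right\}_b}

\begin{document}
\title{3nj symbols for the modular double, circle patterns, and volumes of hyperbolic polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\centerline{\bf Abstract}
{\small The b-$6j$ symbols of the modular double of $\mathcal U_q(\mathfrak{sl}(2,\BR))$ are known to give the volume of a hyperbolic tetrahedron for $b\to0$. We extend this relation from tetrahedra to polyhedra, and from an asymptotic statement to an exact one. Our results are (i) a construction of b-$3nj$ symbols for the graphs of all simple polyhedra, with a representation by integrals having a positive integrand, (ii) their semiclassical asymptotics, given by the volume and the rigidity determinant of the polyhedron, and (iii) a proof that the full semiclassical series is Borel summable and sums to the exact symbol for every $b>0$. Results (ii) and (iii) hold for all simple hyperideal polyhedra, and more generally for all simple polyhedra with at least one hyperideal vertex and no obtuse face angle.}
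\end{quote}

\section{Introduction}

The Racah-Wigner coefficients of the modular double of $\mathcal U_q(\mathfrak{sl}(2,\BR))$, $q=e^{\pi\ii b^2}$, are called b-$6j$ symbols. They were introduced by Ponsot and Teschner \cite{PT}. Teschner and Vartanov \cite{TV} found a formula for them with tetrahedral symmetry, and showed by a saddle-point calculation that it yields the volume of a non-ideal hyperbolic tetrahedron for $b\to0$.

Liu, Ming, Sun, Wu and Yang have since proved this for hyperideal tetrahedra, including the one-loop factor, and have treated anti-de Sitter tetrahedra \cite{L1,L2}. Meng and Yang extended the hyperideal case to complex $b$ \cite{MY}. State integrals for three-manifolds, in which all labels are integrated, were studied in \cite{L1,L3}. In these works the results with prescribed dihedral angles concern a single tetrahedron, and the expansions stop at one loop.

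Recoupling more representations leads to $3nj$ symbols, which are attached to trivalent graphs. One expects them to be related to polyhedra. At roots of unity such a relation was conjectured by Costantino, Gu\'eritaud and van der Veen \cite{CGV}. For the modular double it is suggested by three-dimensional gravity \cite{CEZ,Ha}.

We will construct the b-$3nj$ symbols and prove this relation for a class of polyhedra which contains every simple combinatorial type. Finite, ideal and hyperideal vertices may occur together. Our main result, Theorem \ref{main}, expresses the symbol for every $b>0$ through the volume, a one-loop determinant and the Borel sum of a power series in $b^2$. To our knowledge the Borel summation is new already for the tetrahedron. Analogous statements for state integrals of knots were conjectured in \cite{GGM} and proved for the knots $4_1$ and $5_2$ in \cite{FW}.

The key point is positivity. We write the $3nj$ symbol as a quotient of two state integrals of the shadow type \cite{KR}, and insert for each b-$6j$ symbol the $SU(2)$ integral found in \cite{TV}. For the labels occurring here its parameters come in complex conjugate pairs. The resulting Boltzmann weights are those of Spiridonov's extension of the Faddeev-Volkov model \cite{Sp}. The classical limit of such weights is known to describe circle patterns and ideal polyhedra \cite{BS,BMS,BKS}. In our case the saddle point is the circle pattern of the given non-ideal polyhedron, with three circles held fixed as in \cite{MR}. We do not reach all compact polyhedra; see Section \ref{glue}.

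\section{3nj symbols for the modular double}

\subsection{The b-6j symbols}

Let $b>0$ and $Q=b+b^{-1}$. The double sine function $S_b$ is recalled in Appendix \ref{special}. Signs $\pm$ in its argument indicate a product over all choices. For $\al_k\in Q/2+\ii\BR$ put
\begin{gather*}
t_1=\al_{123},\quad t_2=\al_{156},\quad t_3=\al_{246},\quad t_4=\al_{345},\\
q_1=\al_{1245},\quad q_2=\al_{1346},\quad q_3=\al_{2356},\quad q_4=2Q,
\end{gather*}
where multiple indices denote sums. The formula of \cite{TV} reads
\begin{equation}\label{racah}
\sixj{\al_1}{\al_2}{\al_3}{\al_4}{\al_5}{\al_6}
=\prod_{i,j=1}^4S_b(q_j-t_i)^{-\frac12}\int\frac{du}{\ii}\prod_{i=1}^4S_b(u-t_i)S_b(q_i-u),
\end{equation}
with a vertical contour in $3Q/2<\re u<2Q$. The Plancherel measure for a label $Q/2+\ii x$, $x>0$, is
\[
d\mu(x)=4\sinh(2\pi bx)\sinh(2\pi x/b)\,dx .
\]

We use three known properties \cite{PT,TV,L1,L2}. The symbol has tetrahedral symmetry, it is invariant under each reflection $\al_k\to Q-\al_k$, and it satisfies the pentagon identity. To state the latter, label the ten segments between five points. Let $[k]$ be the symbol formed from the six segments avoiding the point $k$, with triangles as coupled triples. Then
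\begin{equation}\label{pent}
\int d\mu(x_{45})\,[1][2][3]=[4][5].
\end{equation}

\subsection{Definition of the b-3nj symbols}

Let $\Ga$ be the graph of a simple convex polyhedron. It has $3n$ edges, $2n$ vertices and $n+2$ faces, and is dual to a simplicial triangulation of the sphere. All graphs below are of this kind. Given labels $\al_e\in Q/2+\ii\BR$ on the edges, we require the b-$3nj$ symbol $Z_\Ga$ to obey the rules of recoupling theory:
\begin{itemize}
\item[(R1)] For the tetrahedral graph, $Z_\Ga$ is the symbol \eqref{racah}, with the edges at each vertex as coupled triples.
\item[(R2)] If $\Ga'$ is obtained by shrinking a triangular face, then $Z_\Ga=\{\cdots\}_b\,Z_{\Ga'}$. The b-$6j$ symbol is formed from the six edges touching the triangle.
\item[(R3)] If $\Ga'$ is obtained by flipping an edge $e$ into $e'$, then $Z_\Ga=\int d\mu(x_{e'})\{\cdots\}_b\,Z_{\Ga'}$. The b-$6j$ symbol is formed from $e$, $e'$ and the four adjacent edges.
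\end{itemize}

Choose a vertex $o$, the root. The three faces at $o$ are called fixed, and the other $n-1$ faces free. Give each face a label $\beta_f=Q/2+\ii x_f$ with $x_f$ real. At a vertex $v$ we number edges and faces so that edge $k$ separates faces $i$ and $j$, where always $\{i,j,k\}=\{1,2,3\}$. Put
\[
J_v=\sixj{\al_1}{\al_2}{\al_3}{\beta_1}{\beta_2}{\beta_3},\qquad
Y=\int\prod_{f\ \rm free}d\mu(x_f)\prod_{v\neq o}J_v .
\]

\begin{thm}\label{exist}
There is exactly one family of functions $Z_\Ga$ satisfying (R1)--(R3). For every root and all labels of the fixed faces, the integral $Y$ converges absolutely and $Y=Z_\Ga J_o$.
\end{thm}

The proof is given in Appendix \ref{recoupling}.

\subsection{A positive integral formula}

We need the following identity \cite[Appendix B.2, Corollary 3]{TV}, for $\re\rho_i=Q/4$:
\begin{align}\label{IJ}
\int d\mu(x)\prod_{i=1}^6&S_b(\rho_i\pm\ii x)=\prod_{i<j\le3}S_b(\rho_i+\rho_j)S_b(\rho_{i+3}+\rho_{j+3})\\
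&\times\int_\BR dy\,S_b(Q-\rho_{456}-\ii y)S_b(Q-\rho_{123}+\ii y)\prod_{i=1}^3S_b(\rho_i-\ii y)S_b(\rho_{i+3}+\ii y).\notag
\end{align}
Let $m_i=(\al_j+\al_k-\al_i)/2$. The substitution $u=(t_2+t_3+t_4-Q)/2+\ii y$ turns the integral \eqref{racah} for $J_v$ into the one on the right of \eqref{IJ}, with $\rho_i=m_i-\ii x_i$ and $\rho_{i+3}=m_i+\ii x_i$. The sixteen differences $q_j-t_i$ are the nine sums $\rho_i+\rho_{j+3}$, the six numbers $Q-\rho_i-\rho_j$ with both indices in the same triple, and $2Q-\sum\rho_i$. Using $S_b(x)S_b(Q-x)=1$ we obtain $J_v=\Delta_v\hat J_v$, where
\begin{gather}
\hat J_v=\prod_{k=1}^3W_{Q-\al_k}(x_i,x_j)^{\frac12}\int d\mu(x_v)\prod_{i=1}^3W_{m_i}(x_v,x_i),\label{star}\\
W_m(x,y)=S_b(m\pm\ii x\pm\ii y),\qquad
\Delta_v=\bigg(\frac{S_b(\al_{123}-Q)}{S_b(2m_1)S_b(2m_2)S_b(2m_3)}\bigg)^{\frac12}.\notag
\end{gather}
The weight $W_m$ is positive for real $m\in(0,Q)$.

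Let $\hat Y$ be the integral obtained from $Y$ by replacing each $J_v$ by \eqref{star}. Its variables sit on nodes, which are the faces and the vertices $v\ne o$. Of these, $3n-2$ are integrated. Its weights sit on links of two kinds: an edge of $\Ga$ links two faces, and an incidence links a vertex to a face. The two square roots on an edge combine, except for the three edges at $o$, which contribute constants.

Write $\re\al_e=Q(\pi-\vartheta_e)/2\pi$. The index of the weight on a link then has real part $Q\vf/2\pi$, where
\begin{equation}\label{phi}
\vf=\pi+\vartheta_e\quad\text{for an edge},\qquad
\vf=\vf_i=\tfrac12(\pi+\vartheta_i-\vartheta_j-\vartheta_k)\quad\text{for an incidence}.
\end{equation}
Put $\Phi_v=\vf_1+\vf_2+\vf_3$. Setting $x=0$ on the fixed faces, define
\[
\tau_\vartheta(x)=\sum_{{\rm links}\ (rs)}(\pi-\vf_{rs})\max(|x_r|,|x_s|)-\pi\sum_{{\rm nodes}\ r}|x_r| .
\]
Let $\mathcal A$ be the set of $\vartheta$ such that $0<\vf_i<\pi$ and $\Phi_v<2\pi$ at all vertices, and $\tau_\vartheta(x)>0$ for $x\neq0$. It is open and convex, since $\tau_\vartheta$ is affine in $\vartheta$. Appendix \ref{angles} shows that $0\in\mathcal A$.

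\begin{thm}\label{positive}
For $\vartheta\in\mathcal A$ the integrals $\hat Y$ and $\hat J_o$ converge absolutely. Their quotient is independent of the labels of the fixed faces, holomorphic in the $\al_e$, and positive for real $\al_e$. The analytic continuation of the b-$3nj$ symbol is
\begin{equation}\label{quot}
Z_\Ga=\frac{\prod_{v\ne o}\Delta_v}{\Delta_o}\,\frac{\hat Y}{\hat J_o}\,.
\end{equation}
\end{thm}

\begin{proof}
By \eqref{decay} the two integrands are bounded by multiples of $e^{-2Q\tau_\vartheta(x)}$ and $e^{-2Q(2\pi-\Phi_o)x_o}$, locally uniformly in $\al$. So both integrals are holomorphic, and positive for real $\al$. For $\vartheta=0$, Theorem \ref{exist} gives \eqref{quot} and the independence of the fixed labels. The latter persists under continuation. The quotient has no poles, because by Appendix \ref{nonzero} the fixed labels can always be chosen with $\hat J_o\neq0$.
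\end{proof}

\section{Relation to hyperbolic polyhedra}

\subsection{An exact volume formula}

Let $P\subset\mathbb H^3$ be a convex polyhedron of finite volume with graph $\Ga$. We allow some vertices of $\Ga$, called hyperideal, to be replaced by triangles perpendicular to their three neighbours. These truncation triangles are not counted as faces. The other vertices are finite or ideal. Let $\theta_e\in(0,\pi)$ be the interior dihedral angles. We assume:
\begin{itemize}
\item[(H1)] At least one vertex is hyperideal. We take it as the root $o$.
\item[(H2)] No face has an obtuse angle at a finite vertex.
\end{itemize}
Condition (H2) holds for the hyperideal polyhedra of Bao and Bonahon \cite{BB}, which exist for every $\Ga$. It also holds whenever all $\theta_e\le\pi/2$.

\begin{thm}\label{main}
Let $\al_e=Q/2-\theta_e/2\pi b$. For every $b>0$ these labels lie in the domain of Theorem \ref{positive}, and
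\begin{equation}\label{mainf}
Z_\Ga=\frac{2^{1-n}\prod_v\kappa_v}{\sqrt{R(P)}}\,\exp\Big(-\frac{\Vol(P)}{\pi b^2}\Big)\,\mathcal F(\pi b^2).
\end{equation}
The function $\mathcal F$ is positive and has an asymptotic expansion $\mathcal F(\hbar)\sim\sum_{k\geq0}a_k\hbar^k$ with $a_0=1$. The series $\mathcal B(t)=\sum a_kt^k/k!$ converges near $0$ and continues analytically along $\BR_+$, and
\begin{equation}\label{borel}
\mathcal F(\hbar)=\frac1\hbar\int_0^\infty dt\;e^{-t/\hbar}\,\mathcal B(t)\qquad\text{for all }\hbar>0 .
\end{equation}
This integral converges in the whole half-plane $\re\hbar>0$.
\end{thm}

The remaining factors in \eqref{mainf} are defined as follows.
\begin{itemize}
\item Let $\nu_f$ be the outward unit normals of the faces, regarded as points of de Sitter space $\{\nu\in\BR^{3,1}:\langle\nu,\nu\rangle=1\}$ with its standard volume element $d\nu$. Keep the three normals at $o$ fixed. The rigidity determinant $R(P)$ is the absolute Jacobian of the map from the $n-1$ free normals to the $3n-3$ products $G_e=\langle\nu_f,\nu_g\rangle$ belonging to the edges not at $o$.
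\item We have $\kappa_v=1$ at a hyperideal vertex and $\kappa_v=2^{-1/4}$ at an ideal vertex. At a finite vertex
\[
\kappa_v=\big(2\cos(\Omega_v/2b^2)\big)^{-\frac12},\qquad\Omega_v=\theta_1+\theta_2+\theta_3-\pi .
\]
This factor is part of the normalization $\Delta_v$ and inherits its branch. Where it is singular, \eqref{mainf} is a statement about $Z_\Ga/\prod\kappa_v$.
\end{itemize}
For a tetrahedron $R(P)=\sqrt{-\det{\rm Gram}(P)}$. If it is hyperideal, the leading term of \eqref{mainf} agrees with the formula in \cite{MY}, including the factor $\frac12$.

In the rest of this section we find the saddle point and compute the leading term. Section \ref{sum} justifies the saddle-point method and proves \eqref{borel}.

\subsection{The classical action}

Put $\hbar=\pi b^2$, $x=l/2\pi b$ and $s(w)=S_b(Q/2+w/2\pi b)$. From now on the angles \eqref{phi} are evaluated at $\vartheta=\theta$. The weight of a link is $s(w_0\pm\ii l\pm\ii l')$, with $w_0=\vf-\pi$ for an edge and $w_0=\vf-\pi-\hbar/2$ for an incidence. By Lemma \ref{gev} its exponential part is $e^{-K_\vf(l,l')/\hbar}$, where
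\begin{gather*}
K_\vf(l,l')=U_\vf(l+l')+U_\vf(l-l'),\\
U_\vf'(y)=\arctan\big(\cot\tfrac\vf2\tanh\tfrac y2\big),\qquad U_\vf(0)=2\Lambda(\vf/2).
\end{gather*}
Here $\Lambda(x)=-\int_0^x\log|2\sin t|\,dt$. Note that $K_{\pi+\theta}=-K_{\pi-\theta}$.

The weights are even in each variable. We may therefore replace $d\mu$ by the signed measure $(4\pi\hbar)^{-1/2}\,2\sinh l\;e^{\pi l/\hbar}\,dl$ on the whole real line. With $d=3n-2$ this gives
\begin{equation}\label{lap}
\hat Y=(4\pi\hbar)^{-\frac d2}\int_{\BR^d}dl\;e^{-A(l)/\hbar}\,h(l,\hbar),\qquad
A=\sum_{\rm links}K_{\vf}(l_r,l_s)-\pi\sum_{r\ \rm integrated}l_r ,
\end{equation}
where the edges at $o$ count one half. The integral $\hat J_o$ has the same form with $d=1$. On the positive orthant $A=\tau_\theta+O(1)$.

The function $K_\vf$ has the following meaning \cite{BS}. Fix a half-space $B_0\subset\mathbb H^3$. A half-space at distance $l>0$ from $B_0$ projects orthogonally onto a disc in the plane $\partial B_0$, whose radius $r$ satisfies $\tanh(r/2)=e^{-l}$. Suppose two such circles meet at a point where their radii enclose the angle $\vf\in(0,\pi)$. Let $2\omega$ be the angle of the arc of the first circle lying inside the second. Napier's analogies for the triangle formed by the two centres and this point give
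\begin{equation}\label{kite}
\omega=U'_\vf(l+l')+U_\vf'(l-l')=\partial_lK_\vf(l,l').
\end{equation}

\subsection{A single vertex}\label{single}

At every vertex of $P$ we have
\begin{equation}\label{gamma}
\gamma_k:=\cos\theta_k+\cos\theta_i\cos\theta_j\ge0,\qquad 0<\vf_i<\pi .
\end{equation}
At a finite vertex this follows from (H2), the spherical law of cosines and the triangle inequalities for the $\pi-\theta_i$. At the other vertices it follows from $\sum\theta_i\le\pi$.

Take any $l_1,l_2,l_3>0$ and put $C_i=\cosh l_i$. Let $G$ be the symmetric $4\times4$ matrix with unit diagonal, $G_{0i}=-C_i$ and $G_{ij}=-\cos\theta_k$, and let $G'$ be its lower $3\times3$ block. Then
\begin{equation}\label{det}
D_v^2:=-\det G=\sum_kC_k^2\sin^2\theta_k+2\sum_kC_iC_j\gamma_k-\det G'\ \ge\ 2\prod_k(1+\cos\theta_k)>0 ,
\end{equation}
the lower bound being the value at $C_i=1$. So $G$ is the Gram matrix of a half-space $B_0$ and three half-spaces at distances $l_i$ from it. The centres $c_1,c_2,c_3$ of their discs form a nondegenerate triangle. Call its angles $\eta_i$.

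\begin{lem}\label{vertex}
The function $u\mapsto\sum_iK_{\vf_i}(u,l_i)-\pi u$ has a unique critical point on $\BR$, which is a nondegenerate minimum. Let $F_v(l)$ be its minimal value plus $\frac12\sum_kK_{\pi+\theta_k}(l_i,l_j)$. For $l\in\BR_+^3$ we have $\partial F_v/\partial l_i=\eta_i/2$, and the Hessian of $F_v$ is positive definite.
\end{lem}

The proof uses an observation about polygons, which we will need again. Consider a convex polygon in a plane at positive distance from $B_0$. Draw it in the Klein model centred at the foot of the common perpendicular. The outward normal of the side cut out by a half-space $g$ then points in the direction of $c_g$. At a finite or ideal vertex the normal turns by less than $\pi$, hence by the unoriented angle $\eta$ between the two directions.

At a truncated vertex the two sides pass through the pole of the truncating line. They converge beyond that line exactly when the centre and the polygon lie on the same side of it. The centre lies on the same side of the truncation plane as $B_0$, because that plane is perpendicular to the polygon. So the total turn is $\eta$ if $B_0$ is on the side of the polygon, and $2\pi-\eta$ if it is on the other side.

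\begin{proof}
The derivative in $u$ equals $-\pi$ at $0$ and tends to $2\pi-\Phi_v>0$. The second derivative is positive. This proves the first claim, for all real $l_i$.

The complement of the three half-spaces is a trihedral region. The part of its boundary at infinity which contains that of $B_0$ is a circular triangle. Let $T_v$ be the part of the region between its apex, or truncation plane, and the plane through the three corners of this triangle. In the Klein model the latter plane is a cross-section separating the circular triangle from $T_v$. The half-space $B_v\supset T_v$ which it bounds therefore has a positive distance $u$ from $B_0$.

The base of $T_v$ is an ideal triangle. The dihedral angles at each of its corners add up to $\pi$, so the dihedral angles along the base are the $\vf_i$. Write $\omega_{rs}$ for the half-angle of the arc of circle $r$ inside disc $s$. The three discs $i$ cut circle $v$ into three complementary arcs. Hence $\sum_i\omega_{vi}=\pi$, and by \eqref{kite} $u$ is the critical point.

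The side face of $T_v$ in plane $i$ has turning angles $\eta_i$, $\pi-(\omega_{iv}-\omega_{ij})$ and $\pi-(\omega_{iv}-\omega_{ik})$. Their sum is $2\pi$, so
\[
\eta_i=2\omega_{iv}-\omega_{ij}-\omega_{ik}=2\,\partial F_v/\partial l_i .
\]

The convexity is known from the theory of circle patterns \cite{CdV,GT,Xu}; here is a short verification. Let $H=G^{-1}$. Then $H_{ii}>0$, $\cos\eta_i=-H_{jk}/\sqrt{H_{jj}H_{kk}}$, and
\[
H_{0k}=-(C_k\sin^2\theta_k+C_i\gamma_j+C_j\gamma_i)/D_v^2<0 .
\]
Differentiating with $dH=-H\,dG\,H$ gives
\[
-\frac{\partial\eta_i}{\partial l_j}=-\sinh l_j\,H_{0k}\sqrt{\frac{H_{jj}}{H_{kk}}}\,\sin\eta_i=:w_{ij}>0,\qquad
\frac{\partial\eta_i}{\partial l_i}=\sum_{j\ne i}w_{ji}\cosh|c_ic_j| .
\]
The second formula uses $\cos\eta_k+\cos\eta_i\cos\eta_j=\sin\eta_i\sin\eta_j\cosh|c_ic_j|$. Being a Hessian, this matrix is symmetric. It is strictly diagonally dominant with positive diagonal, hence positive definite.
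\end{proof}

\subsection{The saddle point}\label{saddle}

Attach to the truncation triangle at $o$ the half-infinite cylinder bounded by the three fixed face planes. The union with $P$ is locally convex, hence convex. Choose $B_0$ inside this cylinder, at positive distance from its boundary. Then $B_0$ has a positive distance $l_f$ from every face plane. It lies on the same side as $P$ of every truncation plane except the one at $o$.

Put $\sigma_o=-1$, and $\sigma_v=1$ for $v\neq o$. Our observation about polygons, applied to the faces of $P$, gives
\begin{equation}\label{flat}
\sum_{v\in f}\sigma_v\eta_{vf}=\begin{cases}2\pi&\text{if $f$ is free},\\ 0&\text{if $f$ is fixed}.\end{cases}
\end{equation}
We use the distances of the fixed faces as their labels. Minimizing $A$ over the vertex variables leaves
\[
A^{\rm red}=\sum_{v\ne o}F_v-\pi\sum_{f\ \rm free}l_f .
\]
By Lemma \ref{vertex} this function has positive definite Hessian on the positive orthant. By \eqref{flat} the distances $l_f$ form a critical point. There is none with some $l_f\le0$: each $F_v$ is even in each variable, so $\partial A^{\rm red}/\partial l_f\le-\pi$ there. Thus $A$ has exactly one critical point $l_*$ in $\BR^d$, and it is a nondegenerate minimum.

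A strictly convex function with a critical point grows at least linearly. Hence $\tau_\theta(l)>0$ whenever some face variable is nonzero. If all face variables vanish, then $\tau_\theta=\sum_v(2\pi-\Phi_v)|l_v|$. So $\theta\in\mathcal A$. The labels in Theorem \ref{main} have $\vartheta=\theta/(1+b^2)$, which lies in $\mathcal A$ by convexity. This proves the first assertion of the theorem.

\subsection{The critical value}\label{value}

We have $S_b(2m_i)=s(2\vf_i-\pi)$. The numerator $S_b(\al_{123}-Q)$ in $\Delta_v$ equals $s(-\sum\theta_i)$ at a hyperideal vertex and $S_b(b/2)=2^{-1/2}$ at an ideal one. At a finite vertex the functional equation turns it into $s(\pi-\Omega_v)/(2\cos(\Omega_v/2b^2))$. All these arguments of $s$ lie in $(-\pi,\pi)$. So $\Delta_v/\kappa_v$ is positive, and Lemma \ref{gev} gives
\begin{equation}\label{Delta}
\Delta_v=\kappa_v\,e^{-V_v/\hbar}\,(1+O(\hbar)),\qquad V_v=\tfrac12\Big(\Lambda(\Phi_v)-\sum_i\Lambda(\vf_i)\Big).
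\end{equation}
By \eqref{flat}, the exponential factor in \eqref{quot} is $e^{-\mathcal V/\hbar}$ with
\[
\mathcal V=\sum_v\sigma_v\Big(V_v+F_v-\sum_il_i\frac{\partial F_v}{\partial l_i}\Big).
\]
Since the vertex variables are critical, subtracting the last sum replaces every term $U_\vf(y)$ in $F_v$ by $U_\vf-yU_\vf'$. For $0<\vf<\pi$,
\[
U_\vf-yU'_\vf=\Lambda(\vf)+\Lambda\big(\tfrac{\pi-\vf}2+U'_\vf\big)+\Lambda\big(\tfrac{\pi-\vf}2-U'_\vf\big).
\]
Indeed, both sides agree at $y=0$ and have derivative $-yU''_\vf$. They vanish for $y\to\infty$.

By Theorem \ref{positive}, $\mathcal V$ does not depend on $B_0$. Let $B_0$ shrink to a point at infinity, which we take as $\infty$ in the upper half-space model. All sums $l+l'$ tend to infinity, and the $\omega_{rs}$ become the corresponding angles of Euclidean circles. The constant terms at $v$ add up to
\[
\tfrac12\Big(\Lambda(\Phi_v)+\sum_i\Lambda(\vf_i)+\sum_i\Lambda(\theta_i)\Big)=\Vol(T_v).
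\]
This is the known volume of a tetrahedron with three ideal vertices \cite{Vi}, or, in the truncated case, of half an ideal prism \cite{Le}. Therefore
\begin{equation}\label{V}
\mathcal V=\sum_v\sigma_v\Big(\Vol(T_v)+\sum_i\big(\Lambda(\omega_{vi})+\Lambda(\omega_{iv})\big)-\frac12\sum_{i\ne j}\Lambda(\omega_{ij})\Big),
\end{equation}
where the last sum runs over ordered pairs of faces at $v$.

To identify \eqref{V} we extend the edges of $P$ to infinity, as is done for tetrahedra in \cite{Mo}. For a polygon $X$ on a hemisphere, let $M(X)$ be the volume of the region vertically above it. Decomposing $X$ into signed triangles with a vertex at the top of the hemisphere writes $M(X)$ as a sum over the sides of $X$. The contribution of a side is additive under subdivision and changes sign with the outward normal. A complete chord whose outward normal points to an arc of half-angle $\omega$ contributes $\Lambda(\omega)$ \cite{Mi}.

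The polyhedron $P$ is bounded above by the truncation triangle at $o$, and below by the rest of its boundary. Each $T_v$ is bounded above by its base, and below by the rest of its boundary. The truncation triangles thus cancel in the following difference:
\[
\Vol(P)-\sum_v\sigma_v\Vol(T_v)=\sum_v\sigma_vM(\text{base of }T_v)+\sum_f\Big(M(f)-\sum_{v\in f}\sigma_vM(T_{vf})\Big).
\]
Here $T_{vf}$ is the side face of $T_v$ in the plane of $f$. The base of $T_v$ gives $\sum_i\Lambda(\omega_{vi})$. In the bracket the truncating sides cancel, and the base side of $T_{vf}$ gives $\sigma_v\Lambda(\omega_{fv})$.

It remains to consider the line through an edge $e=vv'$ between faces $f$ and $g$. On it, $T_v$ has a ray which starts at an end of $e$. This ray contains $e$ if $v\ne o$, and points away from $e$ if $v=o$. The edge minus the two signed rays is therefore $-\frac12(\sigma_v+\sigma_{v'})$ times the complete line. It contributes $-\frac12(\sigma_v+\sigma_{v'})\Lambda(\omega_{fg})$. Comparison with \eqref{V} shows that $\mathcal V=\Vol(P)$.

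\subsection{The one-loop factor}\label{loop}

We first integrate over a vertex variable $u$. Put
\[
p(u)=\prod_i2\big(C_i-\cos(\vf_i+\ii u)\big).
\]
By Lemma \ref{gev} the shifts by $-\hbar/2$ in the three weights contribute $|p|^{-1/2}$ to the amplitude $h$. The Gaussian integration thus gives the factor $\sqrt2\,\sinh u\,(|p|\,\partial_u^2A)^{-1/2}$.

We have $\arg p=\partial_uA+\pi$. At the critical point, therefore, $\im p=0$ and $|p|\,\partial_u^2A=|\partial_u\im p|$. Expanding the product gives $\im p=8\sinh u\;\mathsf q(\cosh u)$ with
\[
\mathsf q(z)=z^2\sin\Phi_v-z\sum_kC_k\sin\theta_k+\sum_kC_iC_j\sin\vf_k+\prod_k\sin\vf_k .
\]
The identities $\sin\theta_i\sin\theta_j-2\sin\Phi_v\sin\vf_k=\gamma_k$ and $4\sin\Phi_v\prod\sin\vf_k=\det G'$ show that the discriminant of $\mathsf q$ is \eqref{det}. Hence $|\partial_u\im p|=8D_v\sinh^2u$, and the vertex contributes $\frac12D_v^{-1/2}$.

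Let $\Theta_f=\sum_{v\in f}\eta_{vf}$ for the free faces. The Hessian of $A^{\rm red}$ is $\frac12\partial\Theta/\partial l$. After the integration over the faces, the leading coefficient of $\hat Y/\hat J_o$ is $2^{1-n}\tilde R^{-1/2}$, where
\begin{equation}\label{Rt}
\tilde R=\frac{\prod_{v\ne o}D_v}{D_o}\;\frac{\det(\partial\Theta_f/\partial l_g)}{\prod_{f\ \rm free}\sinh^2l_f}\,.
\end{equation}

We show $\tilde R=R(P)$ by a change of variables of the kind used in \cite{Ko}. Take a disc made of triangles $v$ of the triangulation dual to $\Ga$. Let the normals $\nu_f$ at its corners vary near those of $P$, with $B_0$ fixed. We claim that
\begin{equation}\label{shell}
\prod_fd\nu_f=d\mathsf h\;\frac{\prod_fd(\cosh l_f)\prod_edG_e}{\prod_vD_v}\prod_{f\ \rm interior}\sinh l_f\;\delta(\Theta_f-2\pi),
\end{equation}
where $d\mathsf h$ is a fixed Haar measure on the stabilizer of $B_0$.

For one triangle this is the usual expression of the Lebesgue measure on three vectors of $\BR^{2,1}$ through their Gram matrix. Any triangulated disc can be built from one triangle by steps of two kinds. The first adds a triangle with a new corner. The new normal is then determined by three new inner products, with Jacobian $D_v$. The second adds a triangle with one new edge $e$ and makes a corner $f$ interior. The new factors in \eqref{shell} then integrate to one, because $|\partial G_e/\partial\eta_{vf}|=D_v/\sinh l_f$. This proves \eqref{shell}.

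Apply \eqref{shell} to the complement of the triangle $o$, and divide by \eqref{shell} for that triangle. Integrating the delta functions over the free $l_f$ gives $\prod_{\rm free}d\nu_f=\tilde R^{-1}\prod_{e\not\ni o}dG_e$. So $\tilde R=R(P)$.

\section{Borel summation of the semiclassical series}\label{sum}

Call a function $\mathcal G(\hbar)$ Gevrey on a set if there are constants $g_k$ and $C$ with
\[
\Big|\mathcal G(\hbar)-\sum_{k<N}g_k\hbar^k\Big|\le C^{N+1}N!\,|\hbar|^N\qquad\text{for all }N\geq 0 .
\]
For small $\hbar$ this property is preserved by products and exponentials, and by reciprocals if $g_0\neq0$. A function which is $O(e^{-c/|\hbar|})$ is Gevrey with zero expansion.

We use the theorem of Nevanlinna and Sokal \cite{So}. If $\mathcal G$ is holomorphic and Gevrey on a disc $\re(1/\hbar)>c$, then its Borel transform converges near $0$ and continues along $\BR_+$, and the Laplace integral \eqref{borel} converges to $\mathcal G$ on that disc. The difficulty is that the disc is tangent to the imaginary axis, where $e^{-A/\hbar}$ does not decay on the real contour.

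\subsection{Deformation of the contour}

The following applies to both $\hat Y$ and $\hat J_o$. Put $a(l)=A(l)-A(l_*)$. By Section \ref{saddle}, $a$ is comparable to $\min(|l-l_*|^2,|l-l_*|)$. The gradient and Hessian of $A$ are bounded. Since $yU_\vf'-U_\vf$ is bounded, we also have $(l-l_*)\cdot\nabla A=a+O(1)$. Define
\[
X=l-l_*+\lambda\nabla A .
\]
For large $\lambda$ there is $c>0$ with $X\cdot\nabla A\ge ca$ everywhere. Outside a large ball this follows from the preceding estimate. Inside the ball it follows from $|\nabla A|\ge c'|l-l_*|$, which holds because $l_*$ is the only critical point and is nondegenerate.

Consider the contour $z=l+\ii\delta X(l)$ for small $\delta>0$. An argument $y=l_r\pm l_s$ is moved to $y+\ii\delta y'$, where $y'=y+O(1)$ and $|y'|\le C|l-l_*|$. Along the way $U''_\vf=\frac12\sin\vf/(\cosh y-\cos\vf)$ remains $O(e^{-|y|})$. Taylor's formula gives
\[
A(z)-A(l_*)=a+\ii\delta\,X\cdot\nabla A+O(\delta^2a).
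\]
For small $\delta$, both the real and the imaginary part exceed a positive multiple of $a$. Hence
\begin{equation}\label{good}
\re\big(e^{-\ii\chi}(A(z)-A(l_*))\big)\ge c\,a(l)\qquad\text{for }0\le\chi\le\pi/2,
\end{equation}
with a new constant $c>0$.

Let $\psi=\arctan\delta$. The moved arguments stay within $O(\delta)$ of the line $e^{\ii\psi}\BR$. So all functions $s$ are evaluated in the strip of Appendix \ref{special}, and the integrand is holomorphic in the half-plane $\re(e^{-\ii\psi}\hbar)>0$. By \eqref{asym} its modulus is bounded there, locally uniformly in $\hbar$, by a multiple of
\[
\exp\Big(-\tau_\theta(l)\,\re\frac{1+\ii\delta}\hbar-\frac{\tau_0(l)}\pi\Big).
\]
The second term comes from the shifts by $-\hbar/2$ and the factors $\sinh z_r$. For $\hbar>0$ this bound holds uniformly during the deformation, so Cauchy's theorem shows that the integral is unchanged. The new contour therefore continues it to the whole half-plane. Using $-\delta$ as well, we continue it to a neighbourhood of $\{\re\hbar\ge0,\ \hbar\ne0\}$.

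\subsection{Gevrey estimates}

Let $\hbar$ be small, with $\chi=\arg\hbar\in[0,\pi/2]$. Negative $\chi$ follows by complex conjugation. By Lemma \ref{gev} the amplitude in \eqref{lap} satisfies $|h|\le Ce^{C|l|}$ on the contour. In a complex neighbourhood of $l_*$ it is holomorphic and uniformly Gevrey. By \eqref{good}, the part of the contour outside any neighbourhood of $l_*$ contributes $O(e^{-c/|\hbar|})$ relative to $e^{-A(l_*)/\hbar}$.

What remains is analytic stationary phase \cite{Sj}. The holomorphic Morse lemma gives coordinates with $A-A(l_*)=e^{\ii\chi}\zeta\cdot\zeta$. By \eqref{good} we have $\re(\zeta\cdot\zeta)\ge c|\zeta|^2$ on the contour, which is thus locally a graph over $\re\zeta$. Scaling $\im\zeta$ to zero moves it to a real ball, with another exponentially small error.

Expand $h=\sum_{k<N}h_k\hbar^k+O(C^{N+1}N!|\hbar|^N)$, where $|h_k|\le C^{k+1}k!$. Expand each $h_k$, multiplied by the Jacobian, to order $2(N-k)$ in $\zeta$. Odd terms integrate to zero. Cauchy's estimates and the Gaussian moments bound each remainder by $C^{N+1}k!(N-k)!\,|\hbar|^N$, with a larger $C$. All constants are uniform in $\chi$.

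It follows that $\hat Y$ and $\hat J_o$, with their exponential factors removed, are Gevrey for small $\hbar$ with $\re\hbar\ge0$. Their leading coefficients are those computed in Section \ref{loop}.

\subsection{End of the proof of Theorem \ref{main}}

Define $\mathcal F$ by \eqref{mainf}. It is positive for $\hbar>0$ by Theorem \ref{positive} and the positivity of $\Delta_v/\kappa_v$. The factors $e^{V_v/\hbar}\Delta_v/\kappa_v$ are holomorphic and nonzero for $|\arg\hbar|<\pi$, and Lemma \ref{gev} shows that they are Gevrey. So $\mathcal F$ is Gevrey for small $\hbar$ with $\re\hbar\ge0$. Sections \ref{value} and \ref{loop} give $a_0=1$.

Next let $\hbar\ne0$ be any point with $\re\hbar\ge0$. Moving $B_0$ varies the three fixed labels in an open set, since $D_o\neq0$, and does not change $\mathcal F$. By Appendix \ref{nonzero} we can arrange $\hat J_o\neq0$ at the given point. So $\mathcal F$ is holomorphic there.

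Consequently $\mathcal F$ is bounded on every disc $\re(1/\hbar)>c$ with $c>0$, and the Gevrey estimates extend to that disc after enlarging $C$. The theorem of Nevanlinna and Sokal applies to each of these discs, and they exhaust the half-plane $\re\hbar>0$. \qed

\section{Applications}

\subsection{Polyhedra without hyperideal vertices}\label{glue}

Suppose that three edges cut $\Ga$ into two parts, each with more than one vertex. Let $\Ga_1$ and $\Ga_2$ be obtained by collapsing one part or the other to a vertex. Place the root in one part, and integrate first over the faces lying entirely in the other. Theorem \ref{exist} then gives $Z_\Ga=Z_{\Ga_1}Z_{\Ga_2}$.

Now glue two polyhedra satisfying (H1) and (H2) along congruent truncation triangles. The symbol of the resulting polyhedron is the product of two expressions \eqref{mainf}. It is again given by a Borel sum, with the total volume in the exponent. This covers many polyhedra all of whose vertices are finite.

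We prove nothing for polyhedra which have neither a hyperideal vertex nor such a decomposition, for example the right-angled dodecahedron. Our choice of $B_0$ is not available for them.

\subsection{Supersymmetric gauge theories}

In \cite[Section 6]{TV} the integral in \eqref{star} is read as the partition function of an $\mathcal N=2$ theory with gauge group $SU(2)$ on the squashed three-sphere. In the same dictionary $d\mu$ is a vector multiplet and $W_m$ a bifundamental chiral multiplet. Up to the three constant square roots, $\hat Y$ is thus the matrix integral of a quiver theory with gauge group $SU(2)^{3n-2}$, with the fixed faces as flavor nodes. For the masses chosen in Section \ref{saddle}, Section \ref{sum} shows that this integral equals the Borel sum of the expansion around a single saddle point, the circle pattern of $P$.

\appendix

\section{Special functions}\label{special}

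The function $s(w)=S_b(Q/2+w/2\pi b)$ is defined for $|\re w|<\pi+\hbar$ by
\begin{equation}\label{sdef}
\log s(w)=-\int_{\BR+\ii0}\frac{dt}{4t}\,\frac{\sinh wt}{\sinh\pi t\,\sinh\hbar t}\,,\qquad\hbar=\pi b^2 .
\end{equation}
The function $S_b$ is meromorphic, with poles at $-jb-k/b$ for integers $j,k\ge0$. It satisfies \cite{Ru}
\[
S_b(x)S_b(Q-x)=1,\qquad S_b(x+b^{\epsilon})=2\sin(\pi b^{\epsilon}x)S_b(x)\quad(\epsilon=\pm1).
\]

For $|\psi|<\pi/2$, rotating the contour by $e^{-\ii\psi}$ continues \eqref{sdef} to $\re(e^{-\ii\psi}\hbar)>0$, in the strip $|\re(e^{-\ii\psi}w)|<\re(e^{-\ii\psi}(\pi+\hbar))$. Moving the contour off $t=0$, separately for the two exponentials in $\sinh wt$, gives
\begin{equation}\label{asym}
\log s(w)=\mp\frac{\ii w^2}{8\hbar}+O(1)\qquad\text{for }\im(e^{-\ii\psi}w)\to\pm\infty .
\end{equation}
This is uniform in closed substrips and locally uniform in $\hbar$. For $b>0$ and $0<\sigma<Q$ we have in particular
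\begin{equation}\label{decay}
|S_b(\sigma+\ii y)|\le C\,e^{-\pi(Q/2-\sigma)|y|},\qquad|S_b(Q/2+\ii y)|=1 .
\end{equation}

Let $L(w)=\frac12\int_0^w\log(2\cos\frac t2)\,dt$. For $-\pi<w<\pi$ it equals $-\Lambda(\frac{\pi+w}2)$. The function used in the text is $U_\vf(y)=-L(\vf-\pi+\ii y)-L(\vf-\pi-\ii y)$. The next lemma is a uniform version of a known property of the quantum dilogarithm \cite{GK}.

\begin{lem}\label{gev}
Let $\epsilon>0$. The function $\log s(w)-L(w)/\hbar$ is Gevrey with vanishing constant term for $|\hbar|\le1$, $|\arg\hbar-\psi|\le\pi/2-\epsilon$, uniformly in the strip $|\re(e^{-\ii\psi}w)|\le\pi\cos\psi-\epsilon$.
\end{lem}

\begin{proof}
Replacing $1/\sinh\hbar t$ by $1/\hbar t$ in \eqref{sdef} gives $L(w)/\hbar$. The difference $1/\sinh z-1/z$ is odd, holomorphic at $0$, and bounded on the double sector containing $z=\hbar t$. Its $N$th Taylor remainder is therefore at most $C^{N+1}|z|^N$ there. For $N\ge2$ the corresponding remainder of the integral is bounded by a multiple of
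\[
C^{N+1}|\hbar|^N\int_0^\infty(t^{N-2}+t^{N-1})e^{-\epsilon t}\,dt .
\]
The cases $N=0,1$ follow because the coefficient of $\hbar$, namely $\frac1{24}\tan\frac w2$, is bounded in the strip.
\end{proof}

\section{Proof of Theorem \ref{exist}}\label{recoupling}

The algebraic input is the pentagon identity. To justify the exchanges of integrations we use angle structures, in the spirit of \cite{AK,L1}.

\subsection{Decay of the b-6j symbols}

Let $\al_k=Q/2+\ii p_k$. By reflection symmetry we may assume $p_k\ge0$. For every $\epsilon>0$ the modulus of \eqref{racah} is bounded by a constant times each of
\begin{equation}\label{bounds}
e^{-(1-\epsilon)\pi Q(p_1+p_4)},\qquad e^{-(1-\epsilon)\pi Q(p_1+p_2+p_3)/2}.
\end{equation}
Indeed, the prefactor has modulus one. On the line $u=2Q-\sigma+\ii y$, \eqref{decay} bounds the integrand by a multiple of
\[
\exp\Big(-\pi(Q/2-\sigma)\sum_j|y-\im q_j|-\pi\sigma\sum_i|y-\im t_i|\Big).
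\]
The first sum is at least $\im(q_1+q_2-q_3-q_4)=2(p_1+p_4)$. Taking $\sigma$ small gives the first bound. The two sums together are at least
\[
\im(q_1+q_2+q_3+t_1-q_4-t_2-t_3-t_4)=2(p_1+p_2+p_3).
\]
Taking $\sigma=Q/4$ gives the second bound. In both cases a small part of the exponent is kept for the integration over $y$.

Let $\xi_1,\xi_2,\xi_3>0$ have sum $\pi$. Then, for $x_i\ge0$,
\begin{equation}\label{Jbound}
|J_v|\le C_\epsilon\exp\Big(-(1-\epsilon)Q\Big[\sum_i\xi_ix_i+\big(\pi-\max(\xi_2,\xi_3)\big)p_1\Big]\Big).
\end{equation}
To see this, assume $\xi_2\ge\xi_3$. By \eqref{bounds} and tetrahedral symmetry there are bounds with $x_1+p_1$, with $x_2$ and with $(p_1+x_2+x_3)/2$ in the exponent. Take their geometric mean with weights $\xi_1/\pi$, $(\xi_2-\xi_3)/\pi$ and $2\xi_3/\pi$.

\subsection{Absolute convergence}\label{angles}

By Tutte's theorem \cite{Tu}, a 3-connected plane graph with a triangular outer face has a straight-line drawing with strictly convex faces. Draw the triangulation dual to $\Ga$ in this way, with outer triangle $o$. Let $\xi_{vf}$ be the angles of the inner triangles. They add up to $2\pi$ around each free $f$.

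Join each free $f$ to an outer corner by a path. Along every edge of the path, move a small angle to the corner nearer to $f$, within an inner triangle containing that edge. The sum in each triangle remains $\pi$, and the sum around each free $f$ becomes larger than $2\pi$. Since $d\mu\le e^{2\pi Qx}dx$, the bound \eqref{Jbound} shows that $Y$ converges absolutely.

The same angles show that $0\in\mathcal A$. For $x\ge0$, the terms of $\tau_0$ belonging to a vertex $v$ satisfy
\[
\frac\pi2\sum_i\max(x_v,x_i)-\pi x_v\ \ge\ \frac\pi2\max(x_v,x_1,x_2,x_3)\ \ge\ \frac12\sum_i\xi_{vi}x_i .
\]
The last bound gives $\tau_0>0$ if some face variable is nonzero. The middle one covers the remaining case.

We also need the joint integral $\int d\mu(x_{e'})\{\cdots\}_b\,Y_{\Ga'}$ for a flip whose edge does not end at $o$. Delete the edge dual to $e'$ from the triangulation. Both triangulations are simplicial, so neither diagonal of the resulting quadrilateral is an edge. Any two faces then meet in at most one corner or one edge, so the graph is 3-connected.

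Draw it with strictly convex faces and reinsert the diagonal. Let $A_1,A_2<\pi$ be the angles of the quadrilateral at its ends. Without changing any angle sums, we can redistribute the four angles at the diagonal so that they become $tA_1,tA_2$ in one triangle and $(1-t)A_1,(1-t)A_2$ in the other.

By \eqref{Jbound} these two triangles give $x_{e'}$ the coefficient $2\pi-\max(A_1,A_2)>\pi$. The b-$6j$ symbol of the flip adds $\pi$ by \eqref{bounds}. The total exceeds $2\pi$, and still does so after the small transfers above. So the joint integral converges absolutely.

\subsection{Nonvanishing of the denominator}\label{nonzero}

The integral in \eqref{star} does not vanish identically in $x_1,x_2,x_3$. Its rate of decay is independent of the $x_i$, so it can be continued in these variables by deforming a compact part of the contour, taken over the whole line. When $\rho=m_1+\ii x_1$ approaches $-m_2-\ii x_2$, the contour is pinched. This produces a pole whose residue is a nonzero multiple of
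\[
S_b(2m_1)\,S_b(2m_2)\,S_b(-2\ii x_1)\,S_b(-2\ii x_2)\,S_b(m_3\pm\ii x_3\pm\rho).
\]
In all our applications the $S_b(2m_i)$ are finite and nonzero, so the residue is nonzero for generic $x_2,x_3$. The same argument applies to the tilted contours of Section \ref{sum}.

\subsection{Reduction to the tetrahedron}

By \eqref{pent} and Fubini's theorem, the integrals $Y$ have three properties. For the tetrahedral graph, $Y=\{\cdots\}_b\,J_o$. They satisfy (R2) if $o$ is not on the triangle. They satisfy (R3) if $o$ is not an end of the flipped edge.

Let $o$ and $o'$ be adjacent vertices. Together they touch four faces. Unless $\Ga$ is the tetrahedral graph there is a further face $f$. Let $g_1,\dots,g_r$ be its neighbours in cyclic order. If $r\ge4$, planarity prevents $g_1,g_3$ and $g_2,g_4$ from both being adjacent pairs. So one of the edges of $f$ can be flipped within our class of graphs, and this lowers $r$. When $r=3$ we shrink $f$. None of these moves touches $o$ or $o'$.

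Repeating this leads to the tetrahedral graph. For both roots, $Y$ is therefore the root symbol times one and the same iterated integral of b-$6j$ symbols. That integral does not involve the face labels, and by Appendix \ref{nonzero} it is determined by $Y$. Since $\Ga$ is connected, this defines a function $Z_\Ga$ independent of the root.

It satisfies (R1)--(R3), because the root can be chosen away from any given move. The reduction also shows that these rules determine $Z_\Ga$. \qed

\end{document}
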